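# Maz'ya's cone problem for all powers of the Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2002 Maz'ya asked whether solutions of the Dirichlet problem for $(-\Delta)^m$, $m\ge3$, are bounded near a conical boundary point. We determine exactly when they are, for every real order $s>1$ and every dimension $n>2s$, and we find the sharp rate of blow-up otherwise. For $\Delta^3$ the answer is yes if and only if $n\le30$. We also construct Lipschitz domains with unbounded solutions for every $s>1$, for instance for $\Delta^2$ when $n\ge10$. Finally, we show that the Wiener test fails for $\Delta^2$ in $\mathbb R^8$, the last undecided case for integer orders. The finite-difference representation of Abatangelo, Jarohs and Saldaña lets us treat all orders at once.

## 1. Introduction

Throughout, $s>1$ is real, $n>2s$, and
$$L=(-\Delta)^s,\qquad a=\tfrac n2-s,\qquad \beta=\tfrac n2+s .$$
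Let $\mathcal E(u,v)=\int|\xi|^{2s}\mathcal Fu\,\overline{\mathcal Fv}\,d\xi$ and $\mathcal E(u)=\mathcal E(u,u)$. The space $\dot H^s$ is the completion of $C_c^\infty(\mathbb R^n)$ for $\mathcal E$, and $H^s_0(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $\dot H^s$. For a bounded domain $\Omega$ we consider
$$Lu=f\ \text{ in }\Omega,\qquad u\in H_0^s(\Omega),\qquad f\in C_c^\infty(\Omega).\tag{1}$$

Call $\Omega$ *conical* if it is smooth away from $0$ and $\Omega\cap B_1=K\cap B_1$, where $K$ is the cone over a smooth domain $\omega\subset S^{n-1}$ with $\overline\omega\ne S^{n-1}$. Problem 5 of Maz'ya's ICM address [M] asks:

> Let $s=m>2$ be an integer, let $n\ge 2m+3$, and let $\partial\Omega$ have a conic singularity. Is the solution of (1) bounded for every $f$?

Problem 2 of [M] asks whether the Wiener test is valid in these dimensions, and for $m=2$, $n\ge8$. The test says that all solutions of (1) tend to $0$ at $0\in\partial\Omega$ if and only if
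$$\int_0^1\operatorname{cap}_m(\overline B_r\setminus\Omega)\,r^{2m-n-1}\,dr=\infty.\tag{2}$$
Here $\operatorname{cap}_s F$ is the infimum of $\mathcal E(\zeta)$ over all $\zeta\in C_c^\infty$ equal to $1$ near $F$. The minimiser $U_F$ in the closure of this class is the capacitary potential.

### Previous results

* For $m=2$, $5\le n\le7$, and for $m\ge3$, $n\in\{2m+1,2m+2\}$, Maz'ya proved boundedness and the Wiener test in arbitrary domains (see [M]). Eilertsen [E] proved sufficiency of the Wiener condition for $s<1$ and for $n/2-1\le s<n/2$.
* Maz'ya and Plamenevskii [MP] proved boundedness for $\Delta^2$ in conical domains of every dimension. Polyharmonic operator pencils are studied in [KMR, Ch. 7]. As far as I know, that analysis covers $n\le2m+4$, and I claim no novelty for those integer cases.
* Maz'ya and Nazarov [MN] found unbounded solutions in a cone for a different fourth-order operator, whose fundamental solution changes sign.
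* Li [Li] recently constructed unbounded solutions, at points satisfying (2), for $m=2$, $n\ge9$ and for $m\ge3$, $n\ge2m+3$. Those domains have infinitely many holes and are neither conical nor Lipschitz. The case $m=2$, $n=8$ is left open there.

### New results

Put
$$g(\zeta)=2^s\,\frac{\Gamma(\zeta/2+s)}{\Gamma(\zeta/2)},\qquad \theta(\sigma,\xi)=\arg g(\sigma+i\xi)-\arg g(2a-\sigma+i\xi).$$
The argument is continuous on $\{\operatorname{Re}\zeta\ge0\}\setminus\{0\}$ and zero on the positive axis. For $s=m$ we have $g(\zeta)=\zeta(\zeta+2)\cdots(\zeta+2m-2)$. Define
$$\sigma_*=\sigma_*(n,s)=\min\{\sigma\in[0,a]:\ \theta(\sigma,\xi)\le\pi\text{ for all }\xi>0\}.$$

**Theorem 1 (cones).**

(a) For every conical domain there is $\varepsilon>0$ such that every solution of (1) satisfies $|u(x)|\le C_u|x|^{\varepsilon-\sigma_*}$.

(b) If $0\le\sigma<\sigma_*(n,s)$, there are a conical domain in $\mathbb R^n$ and $f\ge0$ such that $|x|^\sigma u$ is unbounded near $0$. In $\mathbb R^{n+1}$ there is such a conical domain which is also Lipschitz.

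(c) There is a threshold $N(s)$ such that $\sigma_*>0$ exactly when $n\ge N(s)$. It is finite exactly when $s>2$, and $N(3)=31$. For integers $m\ge3$ we have $2m+5\le N(m)\le2m+25$, and $N(m)=2m+5$ for all large $m$.

Thus the answer to Problem 5 is yes if and only if $n<N(m)$. Here and below, "Lipschitz" means locally the region above a Lipschitz graph.

Next let $I_{n,s}$ be the mean of $|e-y|^{2s-n}$ over $y\in S^{n-1}$, where $|e|=1$. A beta integral gives
$$I_{n,s}=\frac{\Gamma(n/2)\,\Gamma(2s-1)}{\Gamma(s)\,\Gamma(n/2+s-1)}.$$

**Theorem 2 (Lipschitz domains).** If $I_{n,s}<1/2$, there are $\sigma>0$, a bounded Lipschitz domain in $\mathbb R^{n+1}$ which is smooth away from $0$, and $f\ge0$, such that $|x|^\sigma u$ is unbounded near $0$.

We have $I_{n,2}=4/n$, and $I_{n,m}<1/2$ for $m\ge3$, $n\ge2m+3$ [Li, §2.3]. So Theorem 2 applies to $\Delta^2$ in dimensions at least $10$, and to $(-\Delta)^m$, $m\ge3$, in dimensions at least $2m+4$. Since $I_{n,s}\to0$ as $n\to\infty$, it applies to every real $s>1$ in high dimensions. In particular, the Wiener test fails in high dimensions for every $s>1$.

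**Theorem 3 (dimension eight).** For $\Delta^2$ in $\mathbb R^8$ there are a bounded domain satisfying (2) and a solution of (1) which does not tend to $0$ at $0$.

Together with the results of Maz'ya and Li, this completes the answer to Problem 2. I do not decide whether biharmonic solutions are bounded in every domain of $\mathbb R^8$.

**Method.** Finite differences give $L$ a substitute for locality and a Leibniz rule (§2). With these we extend to all orders the observation of Cioranescu and Murat [CM] that many small holes act as a potential (§3). A cone can therefore imitate $L+c|x|^{-2s}$ with $c>0$. When $\sigma_*>0$, this operator has oscillating unbounded solutions of locally finite energy for suitable $c$. The same phase $\theta$ shows that no cone is worse.

## 2. Localisation by finite differences

Multiplication by $\eta\in C_c^\infty$ is bounded on $\dot H^s$, and its norm is unchanged when $\eta$ is dilated. Hence
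$$\eta(\cdot/\varepsilon)v\rightharpoonup0\quad\text{as }\varepsilon\to0,\qquad v\in\dot H^s.\tag{3}$$

Fix an integer $M>s$ and let $\delta u(x,y)=\sum_{|k|\le M}(-1)^k\binom{2M}{M-k}u(x+ky)$. By [AJS] there are constants $c_1,c_2>0$ such that
$$Lu(x)=c_1\int\frac{\delta u(x,y)}{|y|^{n+2s}}\,dy,\qquad \mathcal E(u,v)=c_2\iint\frac{\delta u\,\overline{\delta v}}{|y|^{n+2s}}\,dx\,dy.\tag{4}$$
The first formula holds on $C_c^\infty$ and the second on $H^s(\mathbb R^n)$. Integer values of $s$ are included. Write $\mathcal L^1_s=L^1((1+|x|)^{-n-2s}dx)$.

**Lemma 4.** (i) For $u\in\mathcal L_s^1$, $Lu$ is a distribution. There is a constant $c=c(n,s)$ such that, outside $\operatorname{supp}u$,
$$Lu(x)=c\int u(y)|x-y|^{-n-2s}dy.$$

(ii) For real $\chi\in C_c^\infty$, $\varepsilon>0$ and $w\in H^s(\mathbb R^n)$,
$$|\mathcal E(\chi w)-\mathcal E(w,\chi^2w)|\le\varepsilon\,\mathcal E(w)+C_{\chi,\varepsilon}\|w\|_{L^2}^2 .$$

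*Proof.* (i) If a test function vanishes near $x$, the term $k=0$ in (4) is absent. Substituting $y\mapsto y/k$ in the other terms gives the formula. Thus $|L\psi|\le C_\psi(1+|x|)^{-n-2s}$ for test functions $\psi$, and the general case follows by duality.

(ii) Let $\Delta_yw=w(\cdot+y)-w$. After a translation in $x$, we may replace $\delta$ by $\Delta_y^{2M}$ in the formula for $\mathcal E$. The discrete Leibniz rule is
$$\Delta_y^{2M}(\chi w)=\chi\,\Delta_y^{2M}w+\sum_{j=1}^{2M}\binom{2M}{j}(\Delta_y^j\chi)\,(\Delta_y^{2M-j}w)(\cdot+jy).$$
We have $|\Delta_y^j\chi|\le C\min(1,|y|)^j$ and $\|\Delta_y^iw\|_{L^2}\le C\min(1,|y|)^{\min(i,s-1/2)}\|w\|_{H^{s-1/2}}$. So the sum has $L^2(dx)$ norm at most $C\min(1,|y|)^{s+1/2}\|w\|_{H^{s-1/2}}$.

The same holds with $\chi^2$ in place of $\chi$. In $\mathcal E(\chi w)-\mathcal E(w,\chi^2w)$ the leading terms cancel, and the rest is $O(\|w\|_{H^s}\|w\|_{H^{s-1/2}})$. Interpolation finishes the proof. ∎

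Fix $R>1$ and a radial $\chi\ge0$ in $C_c^\infty(\{R^{-1}<|x|<R\})$ such that the functions $\chi_j=\chi(R^j\cdot)$, $j\in\mathbb Z$, sum to $1$ on $\mathbb R^n\setminus\{0\}$. Put
$$e_j(u)=\mathcal E(\chi_ju)^{1/2},\qquad l_j(u)=R^{js}\|\chi_ju\|_{L^2}.$$
By scaling, $R^{j\beta}\|\chi_ju\|_{L^1}\lesssim l_j(u)\lesssim e_j(u)\lesssim\mathcal E(u)^{1/2}$. Lemma 4(i) and Cauchy–Schwarz give
$$|\mathcal E(\chi_iu,\chi_jv)|\le CR^{-\beta|i-j|}e_i(u)e_j(v).\tag{5}$$
For $|i-j|\ge3$ this holds with $l$ in place of $e$.

**Lemma 5.** Let $0\notin\Omega$, let $u$ solve (1), and let $0<\gamma<\beta$. If $|u|\le C|x|^{\gamma-a}$ near $0$, then $e_j(u)\le CR^{-j\gamma}$ for all $j$.

*Proof.* The hypothesis gives $l_j\le CR^{-j\gamma}$ for all $j$. For large $j$ we have $\mathcal E(u,\chi_j^2u)=0$. With $w=\sum_{|i-j|\le2}\chi_iu$, this gives
$$e_j^2=\big[\mathcal E(\chi_jw)-\mathcal E(w,\chi_j^2w)\big]-\mathcal E(u-w,\chi_j^2u).$$
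Apply Lemma 4(ii), rescaled, to the bracket. By Lemma 4(i), the last term is bounded by $Cl_j\sum_iR^{-\beta|i-j|}l_i$. Hence
$$e_j^2\le\varepsilon\sum_{|i-j|\le2}e_i^2+C_\varepsilon R^{-2j\gamma}.$$
Since $(e_j)$ is bounded, this holds for all $j$ after increasing $C_\varepsilon$.

The finite number $S_A=\sup_je_j^2\min(R^{2j\gamma},A)$ therefore satisfies $S_A\le5\varepsilon R^{4\gamma}S_A+C_\varepsilon$. Take $\varepsilon$ small and let $A\to\infty$. ∎

## 3. Small holes act as a potential

**Lemma 6.** Let $d>2s$ and $0\le V\in C_c(\mathbb R^d)$. For small $h>0$ there are finite unions $F_h$ of disjoint closed balls, contained in an $o(1)$-neighbourhood of $\operatorname{supp}V$, with the following property.

Let $O\subset\mathbb R^d$ be open. Suppose that, along a sequence $h\to0$,

* $v_h\in H_0^s(\mathbb R^d\setminus F_h)$ and $v_h\rightharpoonup v$ in $\dot H^s$;
* $Lv_h=f_h$ in $O\setminus F_h$, where $f_h\to f$ strongly in $\dot H^{-s}$.

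Then $Lv+Vv=f$ in $O$.

*Proof.* Let $U$ be the capacitary potential of $\overline B_1$ and $\kappa=\mathcal E(U)>0$. The distribution $\mu=LU$ is supported in $\overline B_1$, and $\langle\mu,1\rangle=\kappa$.

For $p\in h\mathbb Z^d$ with $V(p)>0$, define $\rho_p$ by $\kappa\rho_p^{d-2s}=V(p)h^d$. Then $\rho:=\max\rho_p=o(h)$. Put
$$F_h=\bigcup_p\overline B(p,\rho_p),\qquad U_p=U((\cdot-p)/\rho_p).$$
Fix $\phi\in C_c^\infty(O)$ and let $Q=\int V|\phi|^2$.

*Step 1.* Let $G=c|x|^{2s-d}$ be the fundamental solution, $W=G*(V\phi)$, and $W_h=\sum_p\phi(p)U_p$. Then $W_h$ is $\mathcal E$-orthogonal to $H^s_0(\mathbb R^d\setminus F_h)$. By scaling, $\mathcal E(U_p)=V(p)h^d$, and $LW_h\to V\phi$ as distributions.

Since $\mu$ has finite order and $\rho/h\to0$, we have, uniformly in $p\ne q$,
$$\mathcal E(U_p,U_q)=(\rho_p\rho_q)^{d-2s}\big\langle\mu\otimes\mu,\,G(p-q+\rho_px-\rho_qy)\big\rangle=V(p)V(q)h^{2d}G(p-q)(1+o(1)).$$
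The resulting Riemann sums converge, because $\sum_{0<|p-q|<r}h^dG(p-q)\le Cr^{2s}$ for each $p$. Thus $\mathcal E(W_h)\to Q+\mathcal E(W)$. It follows that $W_h\rightharpoonup W$ and $\mathcal E(W_h-W)\to Q$.

*Step 2.* Choose $\zeta\in C_c^\infty$ equal to $1$ near $\overline B_1$, with $\mathcal E(\zeta)\le(1+\varepsilon)\kappa$. Let $b_h=\phi\sum_p\zeta((\cdot-p)/\rho_p)$. For small $h$ we have $\phi-b_h\in C_c^\infty(O\setminus F_h)$.

The diagonal terms of $\mathcal E(b_h)$ sum to $Q\mathcal E(\zeta)/\kappa+o(1)$. By Lemma 4(i), the other terms contribute at most
$$C\rho^{2d}\sum_{p\ne q}|p-q|^{-d-2s}\le C(\rho/h)^{d+2s}\to0.$$
Also $b_h\to0$ in $L^1$, so $b_h\rightharpoonup0$. Finally, $\mathcal E(W_h,b_h)=\mathcal E(W_h,\phi)\to Q$. Therefore
$$\lim\mathcal E(W_h-W-b_h)=Q\big(\mathcal E(\zeta)/\kappa-1\big)\le\varepsilon Q.$$

*Step 3.* We have $\mathcal E(v_h,W_h-W)=-\mathcal E(v_h,W)\to-\int Vv\bar\phi$. Testing the equation with $\phi-b_h$ and using Step 2, we obtain
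$$\mathcal E(v,\phi)+\int Vv\bar\phi=\langle f,\phi\rangle+O(\sqrt\varepsilon).$$
Let $\varepsilon\to0$. ∎

## 4. The operator pencil

We treat two kinds of invariant open sets $K\subset\mathbb R^n\setminus\{0\}$ together.

* In the *conical case*, $K$ is a cone, $\Sigma=S^{n-1}$, and we take $R=2$.
* In the *periodic case*, $RK=K$ and $\Sigma=(\mathbb R/(\log R)\mathbb Z)\times S^{n-1}$, with coordinate $t=\log r$, where $r=|x|$.

Functions on $\Sigma$ are identified with invariant functions on $\mathbb R^n\setminus\{0\}$. They expand in modes $r^{i\xi}Y_k$, where $Y_k$ is a spherical harmonic of degree $k$. In the conical case $\xi=0$, and in the periodic case $\xi\in(2\pi/\log R)\mathbb Z$.

Let $P(z)$ multiply such a mode by $P_k(z+i\xi)$, where
$$P_k(z)=g(a+k+z)\,g(a+k-z),\qquad|\operatorname{Re}z|<\beta.$$
The classical formula for the Fourier transform of $r^\lambda Y_k$ [SW, Ch. IV] gives
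$$L(r^{z-a}\phi)=r^{z-a-2s}P(z)\phi\quad\text{in }\mathbb R^n\setminus\{0\}.\tag{6}$$
This extends from single modes to all $\phi\in L^2(\Sigma)$, since $\phi\mapsto r^{z-a}\phi$ is continuous into $\mathcal L^1_s$.

We have $P_k(i\xi)>0$. By Stirling's formula, uniformly for $|\gamma|<\beta$,
$$P_k(\gamma+i\xi)=(k^2+\xi^2)^s\big(1+O((k+|\xi|)^{-1})\big)\quad\text{as }k+|\xi|\to\infty.\tag{7}$$

Let $\mathfrak a_z(\phi,\psi)=\langle P(z)\phi,\psi\rangle$, and give $H=H^s(\Sigma)$ the scalar product $\mathfrak a_0$. Let $C_1$ multiply each mode by $(1+k+|\xi|)^{-1/2}$. By (7),
$$\mathfrak a_z(\phi,\psi)=\mathfrak a_0\big((1+C_1C_2(z))\phi,\psi\big),$$
where $C_1$ and $C_2(z)$ are compact, $C_2$ is holomorphic, and $C_2(0)=0$.

A *constraint* is a pair $(X,\mathfrak v)$, where $X\subset H$ is a closed subspace and $\mathfrak v$ is a bounded nonnegative Hermitian form on $H$. We call $z$ an *eigenvalue* of the constraint if some nonzero $\phi\in X$ satisfies $(\mathfrak a_z+\mathfrak v)(\phi,\psi)=0$ for all $\psi\in X$.

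A function $V\ge0$ stands for the form $\int_\Sigma V\phi\bar\psi$. A set $K$ stands for $(H_K,0)$, where $H_K$ is the closure of the smooth functions on $\Sigma$ supported in $K$. By (6), eigenfunctions for $K$ satisfy $L(r^{z-a}\phi)=0$ in $K$. The form adjoint to $\mathfrak a_z$ is $\mathfrak a_{-\bar z}$. By the Fredholm alternative, $-\bar z$ is therefore an eigenvalue whenever $z$ is.

A constraint defines a contraction $T:H\to X$ by $(\mathfrak a_0+\mathfrak v)(T\phi,\psi)=\mathfrak a_0(\phi,\psi)$ for all $\psi\in X$. We say that constraints *converge* if their operators $T$ converge in the weak operator topology. This holds, for example, when $X=H$ and the forms $\mathfrak v$ converge in norm.

**Lemma 7.** Suppose that a sequence of constraints converges and that $z_0$ is an eigenvalue of the limit. Then every neighbourhood of $z_0$ contains an eigenvalue of each sufficiently late constraint.

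*Proof.* A number $z$ is an eigenvalue exactly when $1+TC_1C_2(z)$ is not invertible. This is equivalent to non-invertibility of $Q(z)=1+C_2(z)TC_1$. By compactness of the two outer factors, $Q_j\to Q$ in norm, locally uniformly in $z$.

Since $Q(0)=1$, the analytic Fredholm theorem shows that $Q$ is invertible on small circles about $z_0$. Suppose infinitely many $Q_j$ were invertible throughout the disc bounded by such a circle. By the maximum principle, their inverses would be uniformly bounded at $z_0$. Then $Q(z_0)$ would be invertible, a contradiction. ∎

**Lemma 8.** Let $K$ have an eigenvalue $z$ with $0<\gamma:=\operatorname{Re}z<a$. Let $\Omega$ be bounded, with $\Omega\cap B_1=K\cap B_1$. Then there is $f\ge0$ in (1) such that $|x|^\sigma u$ is unbounded near $0$ for every $\sigma\in[0,a-\gamma)$.

*Proof.* Let $\phi$ be an eigenfunction for $-\bar z$, and put $Z=r^{-\bar z-a}\phi$. Then $LZ=0$ in $K$, and $e_j(Z)=cR^{j\gamma}$ with $c>0$. Also $\chi_jZ\in H_0^s(\Omega)$ for $j\ge1$.

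For $v\in C_c^\infty(\Omega)$ let $\Lambda(v)=\sum_{j\ge1}\mathcal E(\chi_jZ,v)$. For $i\ge1$ we have $\sum_{j\in\mathbb Z}\mathcal E(\chi_jZ,\chi_iv)=0$. Hence
$$\Lambda(v)=\sum_{i<1\le j}\mathcal E(\chi_jZ,\chi_iv)-\sum_{j<1\le i}\mathcal E(\chi_jZ,\chi_iv).$$
By (5), $|\Lambda(v)|\le C\mathcal E(v)^{1/2}$. So $\Lambda=\mathcal E(Y,\cdot)$ for some $Y\in H_0^s(\Omega)$.

Put $Z_+=\sum_{j\ge1}\chi_jZ$. Both $Z_+$ and $Y$ vanish outside $\Omega$. They are different, because $e_j(Z_+)\to\infty$. Choose $0\le f\in C_c^\infty(\Omega)$ with $\int(Z_+-Y)f\ne0$.

Suppose $|x|^\sigma u$ is bounded near $0$. Lemma 5 gives $e_i(u)\le CR^{-i(a-\sigma)}$, and $a-\sigma>\gamma$. By (5), the series
$$\sum_{j\ge1}\sum_{i\in\mathbb Z}\mathcal E(\chi_jZ,\chi_iu)$$
converges absolutely.

Summing first in $i$ gives $\sum_{j\ge1}\mathcal E(\chi_jZ,u)=\int Z_+f$. For fixed $i$, approximating $u$ by test functions and using (5) shows that the sum in $j$ is $\mathcal E(Y,\chi_iu)$. So the series also equals $\mathcal E(Y,u)=\int Yf$, a contradiction. ∎

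The next lemma makes a domain Lipschitz at the cost of one dimension.

**Lemma 9.** Let $K\subset\mathbb R^n$ be conical or periodic and smooth away from $0$. Suppose it has an eigenvalue $z$ with $0<\operatorname{Re}z<a$, and let $0\le\sigma<a-\operatorname{Re}z$. Then there are a bounded Lipschitz domain in $\mathbb R^{n+1}$, smooth away from $0$, and $f\ge0$, such that $|\cdot|^\sigma u$ is unbounded near $0$. If $K$ is a cone, the domain is conical.

*Proof.* In $\mathbb R^{n+1}$ the parameter $a$ becomes $a+\frac12$. First we note that
$$H_{K\times\mathbb R}=\{\psi\in H:\ \psi=0\text{ a.e. outside }K\times\mathbb R\}.\tag{8}$$
Indeed, the image of the axis $\{0\}\times\mathbb R$ has codimension $n>2s$ in $\Sigma$. By (3), applied in the transverse variables, any such $\psi$ is a weak limit of functions of the same kind that vanish near the axis. Away from the axis the boundary is smooth, so local translation and mollification apply.

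Let $U=r^{z-a}\phi$, where $\phi$ is an eigenfunction. Since $e_j(U)=cR^{-j\operatorname{Re}z}$, we have $U\in H^s_{\rm loc}(\mathbb R^n)$, including at the origin. Regard $U$ as a function on $\mathbb R^{n+1}$ independent of $x_{n+1}$. It solves $LU=0$ in $K\times\mathbb R$, because test functions satisfy
$$\int L_{\mathbb R^{n+1}}\psi\,dx_{n+1}=L_{\mathbb R^n}\int\psi\,dx_{n+1}.$$
By (6) and (8), $z+\frac12$ is an eigenvalue of $K\times\mathbb R$.

Choose $\varrho$ on $\mathbb R^n$ such that $\varrho/|x|$ is smooth and invariant, $\varrho>0$ in $K$, and $\varrho<0$ outside $\overline K$. Then $\varrho$ is Lipschitz, and the sets
$$K_j=\{(x,x_{n+1}):x_{n+1}>-j\varrho(x)\}$$
are invariant Lipschitz domains, smooth away from $0$.

Every compact subset of $K\times\mathbb R$ eventually lies in $K_j$. Every point with $\varrho(x)<0$ eventually lies outside $K_j$. By (8), weak limits of elements of $H_{K_j}$ thus belong to $H_{K\times\mathbb R}$. Passing to the limit against a fixed test function shows that the constraints $K_j$ converge to $K\times\mathbb R$.

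By Lemma 7, some $K_j$ has an eigenvalue as close to $z+\frac12$ as we wish. Apply Lemma 8 to $K_j\cap\{|x|<2,\ x_{n+1}<C\}$, with $C$ large and the edges rounded off. ∎

## 5. Proof of Theorem 1

### Part (c)

We have $\sigma_*>0$ exactly when $\theta(0,2t)>\pi$ for some $t>0$. The product formula for $\Gamma$ gives
$$\theta(0,2t)=\sum_{j\ge0}\Big(\arctan\frac{j+a}t+\arctan\frac{j+s}t-\arctan\frac jt-\arctan\frac{j+a+s}t\Big).$$
This expression is symmetric in $(a,s)$ and increasing in each variable. So the threshold $N(s)$ exists.

For $s=2$ the sum equals $\sum_{j=0}^1\big(\arctan\frac{j+a}t-\arctan\frac jt\big)<\pi$. Hence $\sigma_*=0$ whenever $\min(a,s)\le2$.

As $a\to\infty$, the sum increases to
$$\sum_{j\ge0}\Big(\arctan\frac{j+s}t-\arctan\frac jt\Big)\ge s\int_s^\infty\frac{t\,dx}{t^2+x^2}.$$
The right side tends to $s\pi/2$ as $t\to\infty$. Thus $N(s)<\infty$ for $s>2$. By symmetry, $\sigma_*>0$ when $a=5/2$ and $s$ is large.

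For $s=3$ we have $0<\theta(0,2t)<3\pi/2$. So $\theta(0,2t)>\pi$ exactly when the following quantity is positive, where $b=a+1=n/2-2$:
$$\operatorname{Im}\prod_{j=0}^2(j-it)(a+j+it)=-at\big[3t^4-(b^2-8b-3)t^2+2b(b+1)\big].$$
For $n=30$ the bracket is $3t^4-62t^2+364$, which is always positive. For $n=31$ and $t^2=12$ it equals $-63/2$. Hence $N(3)=31$. Monotonicity in $s$ at $a=25/2$ gives $N(m)\le2m+25$. ∎

### Part (b)

Choose $\sigma_1\in(\sigma,\sigma_*)$. The function $\theta(\sigma_1,\cdot)$ vanishes at $0$ and somewhere exceeds $\pi$, so it equals $\pi$ at some $\xi$. For $z_0=a-\sigma_1+i\xi$ this means that $P_0(z_0)=-c<0$. Thus $z_0$ is an eigenvalue of the conical constraint $(H,c)$, with a constant eigenfunction.

Approximate $c$ boundedly and almost everywhere by continuous functions $V\ge0$ that vanish near the north pole. The forms converge in norm, by Sobolev's inequality. By Lemma 7, we can fix such a $V$ for which $(H,V)$ has an eigenvalue close to $z_0$.

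By part (c), $a>2$, so $d=n-1>2s$. Let $\mathcal S:\mathbb R^d\to S^d$ be inverse stereographic projection and $q(y)=2/(1+|y|^2)$. By conformal invariance (see [B]), $J\phi=q^{d/2-s}\,\phi\circ\mathcal S$ is an isomorphism of $H$ onto $\dot H^s(\mathbb R^d)$, and
$$\mathcal E(J\phi,J\psi)=\sum_k\frac{\Gamma(k+d/2+s)}{\Gamma(k+d/2-s)}\langle\phi_k,\psi_k\rangle .$$
Here $\phi_k$ is the component of degree $k$. The Gamma quotient is asymptotic to $k^{2s}$. By (7), the form $\mathfrak k=\mathfrak a_0-\mathcal E(J\cdot,J\cdot)$ is therefore compact.

The form $V$ corresponds under $J$ to the potential $q^{2s}V\circ\mathcal S\in C_c(\mathbb R^d)$. Let $F_h$ be the holes given by Lemma 6 for this potential. Let $K_h$ be the cone over $S^d\setminus\mathcal S(F_h)$, which is a sphere with finitely many disjoint closed caps removed. Then $JH_{K_h}=H_0^s(\mathbb R^d\setminus F_h)$.

Fix $\phi\in H$, and let $v_h=T_{K_h}\phi\rightharpoonup v$ along a subsequence. For $\psi\in H_{K_h}$,
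$$\mathcal E(Jv_h,J\psi)=\mathfrak a_0(\phi,\psi)-\mathfrak k(v_h,\psi).$$
The right side converges strongly as a functional on $H$. Lemma 6 gives $v=T_{(H,V)}\phi$. So the constraints $K_h$ converge to $(H,V)$.

By Lemma 7, some $K_h$ has an eigenvalue $z$ with $0<\operatorname{Re}z<a-\sigma$. Apply Lemma 8 to $K_h\cap B_2$ with its edges rounded off. Lemma 9 gives the Lipschitz example. ∎

### Part (a)

Steps 1 and 2 extend the imaginary-part argument of [MP; KMR, Ch. 7]. Step 3 is Kondrat'ev's method [K].

*Step 1: the phase.* Fix $\xi>0$. We claim that $\lambda(b)=-\partial_b\arg g(b+i\xi)$ is positive and strictly decreasing for $b\ge0$.

Let $\Psi=\Gamma'/\Gamma$, $x=b/2$, $y=\xi/2$, and
$$p(x)=\operatorname{Im}\Psi(x+iy)=\sum_{j\ge0}\frac y{(x+j)^2+y^2}.$$
Then $2\lambda(b)=p(x)-p(x+s)>0$.

Consider the harmonic function $\operatorname{Im}\Psi''$ on the quadrant $x\ge\frac12$, $y\ge0$. It vanishes on $y=0$ and at infinity. It is nonnegative on $x=\frac12$, because $\operatorname{Im}\Psi(\frac12+iy)=\frac\pi2\tanh\pi y$ is concave for $y\ge0$. By the maximum principle, $p''\ge0$ for $x\ge\frac12$. Hence, for $x>0$,
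$$p'(x)=p'(x+1)-\frac{2xy}{(x^2+y^2)^2}<p'(x+1)\le p'(x+s).$$
This proves the claim.

*Step 2: a strip without eigenvalues.* Let $z=\gamma+i\xi$ with $0\le\gamma\le a-\sigma_*$. Let $\phi\in H_K$ satisfy $\sum_kP_k(z)\|\phi_k\|^2=0$, as any eigenfunction does.

If $\gamma,\xi>0$, then $-\arg P_k(z)=\int_{a+k-\gamma}^{a+k+\gamma}\lambda(b)\,db$. By Step 1, for $k\ge1$,
$$0<-\arg P_k(z)<-\arg P_0(z)\le\theta(\sigma_*,\xi)\le\pi.$$
Taking imaginary parts gives $\phi_k=0$ for all $k\ge1$. The case $\xi<0$ follows by conjugation. If $\gamma=0$ or $\xi=0$, then $P_0(z)\ge0$ and $P_k(z)>0$ for $k\ge1$, with the same conclusion. So $\phi$ is constant. It vanishes outside $\omega$, so $\phi=0$.

Put $\|\phi\|_{\pm,\xi}^2=\sum_k(1+k+|\xi|)^{\pm2s}\|\phi_k\|^2$. By (7), $\operatorname{Re}\mathfrak a_z(\phi,\phi)\ge c\|\phi\|_{+,\xi}^2$ for large $|\xi|$. The eigenvalues are discrete, so there is $\gamma_1\in(a-\sigma_*,\beta)$ such that the strip $0\le\operatorname{Re}z\le\gamma_1$ contains none.

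In that strip, the problem $P(z)\phi=F$ in $\omega$, $\phi\in H_K$, has a holomorphic solution operator $A(z)$, and
$$\|A(\gamma+i\xi)F\|_{+,\xi}\le C\|F\|_{-,\xi}.\tag{9}$$

*Step 3: decay of energy.* Let $\eta,\eta_1\in C_c^\infty(B_1)$ equal $1$ near $0$, with $\eta=1$ and $f=0$ near $\operatorname{supp}\eta_1$. Put $v=\eta u\in H_0^s(K)$ and $F=Lv-\eta_1Lu$. Then $Lv=F$ in $K$.

By Lemma 4(i), $F$ is bounded near $0$ and is $O(|x|^{-n-2s})$ at infinity. Also $F\in\dot H^{-s}$. Therefore
$$\|\chi_jF\|_{\dot H^{-s}}\le C2^{-\beta|j|}.\tag{10}$$

Define the Mellin transforms
$$\hat v(z)=\int_0^\infty r^{a-z}v(r\,\cdot)\frac{dr}r,\qquad\hat F(z)=\int_0^\infty r^{a+2s-z}F(r\,\cdot)\frac{dr}r.$$
By (6), (7) and Plancherel's theorem, $\mathcal E(v)\asymp\int\|\hat v(i\xi)\|_{+,\xi}^2\,d\xi$. The dual statement holds for $F$.

By (10), $\hat F$ is holomorphic for $|\operatorname{Re}z|<\beta$, and $\int\|\hat F(\gamma+i\xi)\|_{-,\xi}^2\,d\xi$ is bounded for $0\le\gamma\le\gamma_1$.

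For almost every $\xi$ we have $\hat v(i\xi)\in H_K$. Testing with products of radial and angular functions gives $\hat v(i\xi)=A(i\xi)\hat F(i\xi)$. By (9) and the Paley–Wiener theorem for a strip, $r^{-\gamma_1}v\in\dot H^s$. Hence
$$e_j(u)\le C2^{-j\gamma_1}\qquad(j\in\mathbb Z).\tag{11}$$

*Step 4: pointwise bounds.* We use the following case of Grubb's regularity theorem [G, Theorem 4.4], in which $H^t_q$ denotes the Bessel potential space on $\mathbb R^n$.

> Let $D$ be smooth and bounded, and let $1<q<\infty$. Suppose that $w\in H_q^t$ for some $t>s-1+1/q$, that $\operatorname{supp}w\subset\overline D$, and that $Lw$ agrees in $D$ with an element of $H_q^{-s}$. Then $w\in H_q^s$.

It implies that, for balls $B'\Subset B$ and $w$ vanishing in $B\setminus D$,
$$\|w\|_{L^\infty(B')}\le C\big(\|w\|_{H^s(B)}+\|w\|_{\mathcal L_s^1}+\|Lw\|_{L^\infty(B\cap D)}\big).\tag{12}$$

To see this, take $\eta,\eta'\in C_c^\infty(B)$ with $\eta=1$ near $\operatorname{supp}\eta'$. Suppose $\eta w\in H_p^s$ with $2\le p<4n$, and put $1/q=1/p-1/(4n)$. In $D$,
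$$L(\eta'w)=\eta'Lw-\eta'L((1-\eta)w)+[L,\eta'](\eta w).$$
The first two terms are bounded, the second by Lemma 4(i). The commutator has order $2s-1$, so the third term lies locally in $H_p^{1-s}\subset H_q^{-s}$. Since $\eta'w\in H_q^{s-1/4}$, Grubb's theorem gives $\eta'w\in H_q^s$.

Starting from $p=2$, we reach $H^s_{4n}\subset L^\infty$ in finitely many steps. The closed graph theorem gives (12).

Now let $u_j=u(2^{-j}\cdot)$. By (11), $e_i(u_j)\le C2^{j(a-\gamma_1)}2^{-i\gamma_1}$. Consequently
$$\|u_j\|_{\mathcal L_s^1}\le C\sum_i2^{-\beta|i|}e_i(u_j)\le C2^{j(a-\gamma_1)}.$$
Cover $\{1/2\le|x|\le1\}$ by small balls, in each of which $K$ agrees with a smooth bounded set. For large $j$, (12) gives $|u_j|\le C2^{j(a-\gamma_1)}$ on this annulus. Away from $0$, (12) applies to $u$ itself. Thus $|u(x)|\le C|x|^{\gamma_1-a}$, and $\gamma_1-a>-\sigma_*$. ∎

## 6. Proof of Theorem 2

We use the potential of the unit sphere, whose relevance for integer orders was shown by Li [Li]. Let $\Phi(x)$ be the mean of $|x-y|^{-2a}$ over $y\in S^{n-1}$. It is radial and continuous, and
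$$\Phi(0)=1,\qquad\Phi|_{S^{n-1}}=I_{n,s},\qquad\Phi\le C(1+|x|)^{-2a},\qquad L\Phi=c_0\,dS.$$
Here $dS$ is surface measure on $S^{n-1}$ and $c_0>0$.

Since $I_{n,s}<1/2$, we can choose $\tau\in(0,1)$ with $I_{n,s}<\tau/(1+\tau)$. For large $R$ put
$$U(x)=\sum_{j\in\mathbb Z}(-\tau)^j\,\Phi(R^{-j}x).$$
The series converges in $\mathcal L^1_s$ and locally uniformly away from $0$, and $U(Rx)=-\tau U(x)$. As $R\to\infty$, the constant value $U_1$ of $U$ on the unit sphere tends to $I_{n,s}-\tau/(1+\tau)<0$.

Fix $R$ so large that $U_1<0$ and that
$$z_0=a+\frac{\log\tau+i\pi}{\log R}$$
has real part in $(0,a)$. Then $U=r^{z_0-a}\phi$ with $\phi$ periodic. By (6), $P(z_0)\phi=c_0\,dS$ on $\Sigma$, and so $\phi\in H$ by (7). Thus $z_0$ is an eigenvalue of the periodic constraint $(H,\mathfrak v)$, where
$$\mathfrak v(\phi,\psi)=\frac{c_0}{|U_1|}\int_{S^{n-1}}\phi\bar\psi\,dS .$$

Mollify this measure in $t$. The forms converge in norm, since $H$ embeds in the space of $\frac12$-Hölder functions of $t$ with values in $L^2(S^{n-1})$. By Lemma 7 we obtain a continuous $V\ge0$ on $\Sigma$ such that $(H,V)$ has an eigenvalue near $z_0$. We may assume that $V$ is supported in the image of $O=\{R^{-1/2}<|x|<R^{1/2}\}$.

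Apply Lemma 6 in $\mathbb R^n$ to $|x|^{-2s}V1_O$, and put
$$K_h=\mathbb R^n\setminus\Big(\{0\}\cup\bigcup_{j\in\mathbb Z}R^jF_h\Big).$$
We check that the constraints $K_h$ converge to $(H,V)$. Fix $\psi\in H$, and let $v_h=T_{K_h}\psi\rightharpoonup v$ along a subsequence. Then $L(r^{-a}(v_h-\psi))=0$ in $K_h$. Choose $\eta\in C_c^\infty(\mathbb R^n\setminus\{0\})$ equal to $1$ near $\overline O$. In $O\setminus F_h$,
$$L(\eta r^{-a}v_h)=L(\eta r^{-a}\psi)-L\big((1-\eta)r^{-a}(v_h-\psi)\big).$$
Since $v_h\to v$ in $L^2(\Sigma)$, the last term converges uniformly on $O$ by Lemma 4(i).

Lemma 6 and (6) give $P(0)(v-\psi)+Vv=0$ in $O$. Outside $\operatorname{supp}V$ this equation follows directly from weak convergence. Hence $v=T_{(H,V)}\psi$.

By Lemma 7, some $K_h$ has an eigenvalue with real part in $(0,a)$. Lemma 9 completes the proof. ∎

## 7. Proof of Theorem 3

Now $s=2$ and $n=8$, so $I_{8,2}=1/2$. We use Li's iteration [Li, §4]. The additional observation is that no amplification is needed: obstacles that multiply the solution by nearly $-1$ already prevent it from decaying.

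*The obstacles.* Let $0\le V\in C_c(\{1/2<|x|<2\})$, and let $\eta\in C_c^\infty$ equal $1$ on $B_3$. The potentials $U_{F_h}$ are bounded in $\dot H^2$. Lemma 6, applied to $\eta-U_{F_h}$, shows that they converge weakly to the unique solution of $LU=V(1-U)$ in $\dot H^2$.

Let $V$ run through radial mollifications of $A\,dS$, where $A>0$. The forms converge in norm. So $U$ converges to the solution of $LU=A(1-U)\,dS$, which is $A\Phi/(c_0+A/2)$. Its value at $0$ tends to $2$ as $A\to\infty$.

All these functions are biharmonic in $B_{1/2}$, so their values at $0$ converge too. Thus there are finite unions $F_j\subset\{1/2<|x|<2\}$ of disjoint closed balls with
$$|U_{F_j}(0)-2|<2^{-j-1}\qquad(j\ge1).$$
Interior estimates give $\operatorname{cap}_2F_j\ge c|U_{F_j}(0)|^2\ge c$.

*Inserting one obstacle.* Let $u$ solve (1) in a bounded domain $G\ni0$, with $f=0$ near $0$. Let $F$ be one of the $F_j$, and let $u^r$ be the solution in $G\setminus rF$. Then $(u-u^r)(r\,\cdot)$ is the element of least energy in
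$$\eta\,u(r\,\cdot)+H_0^2(r^{-1}G\setminus F).$$
As $r\to0$, we have $\eta\,u(r\,\cdot)\to u(0)\eta$ in $\dot H^2$. The subspaces lie in $H^2_0(\mathbb R^8\setminus F)$ and eventually contain each of its test functions. Hence $(u-u^r)(r\,\cdot)\to u(0)U_F$ in $\dot H^2$. It follows that
$$u^r\to u\ \text{ in }H^2,\qquad u^r(0)\to(1-U_F(0))\,u(0).\tag{13}$$

*Iteration.* Let $\Omega_0=B_1$ and $\rho_0=1/2$. Let $u_0\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and put $f=\Delta^2u_0$. Let $u_j$ be the solution in $\Omega_j=\Omega_{j-1}\setminus r_jF_j$. By (13) we can choose $r_j<\rho_{j-1}/8$ so that
$$|u_j(0)|\ge(1-2^{-j-1})|u_{j-1}(0)|,\qquad\|u_j-u_{j-1}\|_{H^2}\le\tfrac16\,2^{-j}|B_{\rho_{j-1}}|^{1/2}.$$
Then $|u_j(0)|\ge1/2$. Choose $\rho_j<r_j/2$ such that $|u_j|\ge1/3$ on $B_{\rho_j}$, and continue.

The functions $u_j$ converge in $H^2$ to some $u$, which belongs to every $H_0^2(\Omega_j)$. Let $\Omega=\bigcap_j\Omega_j\setminus\{0\}$. Cutting off near $0$ and using (3) shows that $u\in H_0^2(\Omega)$. So $u$ solves (1) in the domain $\Omega$.

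We have $\|u\|_{L^2(B_{\rho_j})}\ge\frac16|B_{\rho_j}|^{1/2}$ for every $j$. Hence $u$ does not tend to $0$ at the origin. On the other hand, $\operatorname{cap}_2(\overline B_r\setminus\Omega)\ge cr_j^4$ on each of the disjoint intervals $2r_j\le r\le4r_j$. Therefore (2) holds. ∎
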